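\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\qd}{quad}
\DeclareMathOperator{\arc}{arc}

\begin{document}
\title{Bohr recurrence does not imply topological recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a negative answer to Katznelson's question, which goes back to Veech (1968): there is a syndetic set $A\subseteq\Z$ such that $A-A$ contains no Bohr neighbourhood of $0$. More generally, every infinite abelian group has a set of Bohr recurrence whose Cayley graph has chromatic number bounded by an absolute constant. For $\Z$, recurrence along such a set already fails for a minimal, uniquely ergodic, real-analytic skew product on $\T\times\T^2$. By a theorem of Glasscock, Koutsogiannis and Richter, the fibre $\T^2$ cannot be replaced by $\T$.
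\end{abstract}
\maketitle

\section{Introduction}

Write $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$. For $x$ in $\T^d$ or $\R^d$, let $\|x\|$ be the largest distance from a coordinate of $x$ to $\Z$. Let $G$ be a discrete abelian group. A \emph{Bohr neighbourhood of $0$} is a set containing $\{g:\|\psi(g)\|<\varepsilon\}$ for some homomorphism $\psi:G\to\T^d$ and some $\varepsilon>0$. A set $S\subseteq G$ is \emph{Bohr recurrent} if it meets every Bohr neighbourhood of $0$. A set is \emph{syndetic} if finitely many of its translates cover $G$. A colouring $c$ of $G$ is \emph{$S$-proper} if $c(x+s)\ne c(x)$ for all $x\in G$ and $s\in S$.

\subsection*{The question}
Sums and differences of dense sets are known to have Bohr structure, up to an exceptional set. If $A$ has positive upper Banach density, then $A-A$ contains a Bohr neighbourhood of $0$ apart from a set of density zero (F\o lner \cite{Fo}, following Bogolyubov \cite{Bo}). Jin's sumset theorem \cite{Jin} led to the result that products of two dense sets are \emph{piecewise} Bohr, in $\Z$ \cite{BFW} and in countable amenable groups \cite{BBF}. Di~Nasso and Lupini \cite{DL} proved the same for finite intersections $\bigcap_iA_iA_i^{-1}$. A basic problem behind these results is whether the exceptional set disappears when the sets are syndetic.

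\medskip\noindent\textbf{Question} (Veech \cite{Ve}, Katznelson \cite{Ka}). \emph{If $A\subseteq\Z$ is syndetic, must $A-A$ be a Bohr neighbourhood of $0$?}

\medskip
There are two well-known equivalent forms. Does a Bohr recurrent set $S$ never admit an $S$-proper finite colouring? Is every Bohr recurrent set $S\subseteq\N$ a set of \emph{topological recurrence}? The latter means that every continuous self-map $T$ of a compact metric space has a point $z$ with $\inf_{m\in S}\operatorname{dist}(T^mz,z)=0$. See \cite{GKR} for the equivalences and a detailed history.

\subsection*{Previous results}
On the positive side, Ellis and Keynes \cite{EK} showed that if $A$ is syndetic, then $A-A+A-a$ is a Bohr neighbourhood of $0$ for many $a\in A$. Host, Kra and Maass \cite{HKM} proved that Bohr recurrent sets are sets of recurrence for nilsystems and their proximal extensions. Glasscock, Koutsogiannis and Richter \cite[Theorem A]{GKR} proved this for certain towers of circle extensions. Their class includes all skew products $(x,y)\mapsto(x+\alpha,y+f(x))$ on $\T\times\T$ with $f$ continuous. Griesmer \cite{Gr2} gave a positive answer for subsets of $E-E$, where $E$ is an $I_0$ set. He also recorded that the answer was not known for any countably infinite abelian group.

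On the negative side, K\v r\'\i\v z \cite{Kr} showed that the answer is no if ``syndetic'' is weakened to ``of positive density''. Griesmer \cite{Gr1} showed that in that case $A-A$ need not even contain a translate of a Bohr neighbourhood. Alweiss \cite{Al} disproved a higher-order analogue of the question, about multiple recurrence, but his example is a set of topological recurrence \cite[Appendix A]{Green}. The question itself is still described as open in November 2026 \cite{Ak}.

\subsection*{New results}
We show that the answer is negative in every infinite abelian group.

\begin{mainthm}\label{A}
There is an absolute constant $k$ such that every infinite abelian group $G$ has a Bohr recurrent set $S$ and an $S$-proper colouring with $k$ colours. Equivalently, there is a partition $G=A_1\cup\dots\cup A_k$ such that $\bigcup_i(A_i-A_i)$ is not a Bohr neighbourhood of $0$.
\end{mainthm}

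The proof gives $k=64$ for infinite vector spaces over $\F_2$, $k=1728$ for groups of bounded exponent, and $k=6912^2$ in general. We have not tried to optimize these numbers.

For $G=\Z$, the system that witnesses non-recurrence can be taken very close to those covered by \cite{GKR}.

\begin{mainthm}\label{B}
There are an irrational $\alpha$, a real-analytic map $f:\T\to\R^2$ and a Bohr recurrent set $S\subseteq\N$ such that
\[
T:\T\times\T^2\to\T\times\T^2,\qquad T(x,y)=(x+\alpha,\ y+f(x)),
\]
is minimal and uniquely ergodic, and
\[
\inf_{m\in S}\ \inf_{z\in\T^3}\ \|T^mz-z\|>0 .
\]
\end{mainthm}

In particular, Bohr recurrence does not imply recurrence for distal systems, nor even for isometric extensions of a circle rotation.

In an arbitrary group $G$, a Bohr neighbourhood of the identity is a set containing the preimage of an identity neighbourhood under a homomorphism to a compact group. As in \cite{DL}, a set $A$ is syndetic if $G=FA$ for some finite $F\subseteq G$.

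\begin{maincor}\label{C}
Let $G$ be a group with an infinite abelian subgroup, for instance $\Z$ or any infinite elementary amenable group. Then $G$ has a syndetic subset $A$ such that $AA^{-1}$ is not a Bohr neighbourhood of the identity.
\end{maincor}

\subsection*{The idea}
The core of the paper is Section~\ref{sec:finite}. We start from a Hamming-ball example of the kind used by K\v r\'\i\v z \cite{Kr}, by Katznelson \cite{Ka}, and in Ruzsa's niveau sets \cite{Ru}. It is a Cayley graph with a family of $4$-colourings, each of which is proper outside a small ``bad'' set of vertices. We take the Cartesian product of $n$ copies of this graph, called blocks, so that an edge moves only one block. Three observations finish the construction.

\begin{enumerate}
\item At each vertex of the product, some colouring in the family has few bad blocks. It can be chosen from a rounded histogram of the blocks.
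\item An edge changes at most two entries of the histogram. So among three staggered roundings, one is the same at both ends of the edge. This holds however many entries the histogram has.
\item For each small set $D$ of blocks we add a counter that registers the moves of the blocks in $D$. A colouring can read the counter belonging to the current set of bad blocks. A Bohr set, on the other hand, effectively reads only a bounded number of fixed counters, and so it overlooks some block.
\end{enumerate}

\section{Preliminaries}

Call $S\subseteq G$ \emph{$d$-recurrent} if for every homomorphism $\psi:G\to\T^d$ there is $s\in S$ with $\|\psi(s)\|<1/d$. We use three immediate facts.
\begin{itemize}
\item A set that is $d$-recurrent for every $d$ is Bohr recurrent.
\item The image of a $d$-recurrent set under any homomorphism is $d$-recurrent.
\item A $d$-recurrent subset of $\Z$ has a finite $d$-recurrent subset, by compactness of $\T^d$.
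\end{itemize}

In a vector space of dimension $d$, every family has a spanning subfamily of size at most $d$. We need an approximate version of this for tori.

\begin{lemma}\label{few}
For every $d\ge1$ there is $r=r(d)\ge1$ with the following property. For every family $(v_j)_{j\in J}$ in $\T^d$ there is $J_0\subseteq J$ with $|J_0|\le r$ such that, for each $v\in\langle v_j:j\in J\rangle$, some $w\in\langle v_j:j\in J_0\rangle$ satisfies $\|v+w\|<1/(2d)$.
\end{lemma}

\begin{proof}
Let $Q(x)=\prod_{i=1}^d\cos^{2\ell}(\pi x_i)$. Its Fourier coefficients are nonnegative and supported on $\Lambda=\{-\ell,\dots,\ell\}^d$. Also $\widehat Q(0)=\bigl(4^{-\ell}\binom{2\ell}{\ell}\bigr)^d\ge(2\ell+1)^{-d}$. If $\|x\|\ge1/(2d)$, then $Q(x)\le\eta:=\cos^{2\ell}(\pi/(2d))$. Fix $\ell$ so large that $\eta<(2\ell+1)^{-d}$, and put $r=|\Lambda|$.

For each $\xi\in\Lambda$ that does not annihilate all the $v_j$, choose one $j$ with $\xi\cdot v_j\ne0$. Let $J_0$ be the set of chosen indices, and let $H$ be the closure of $\langle v_j:j\in J_0\rangle$. Any $\xi\in\Lambda$ that annihilates $H$ annihilates every $v_j$, and hence $v$. Integrating against the Haar probability measure of $H$ gives
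\[
\int_HQ(v+w)\,dw=\sum_{\xi\in\Lambda\cap H^\perp}\widehat Q(\xi)\ \ge\ \widehat Q(0)>\eta .
\]
By continuity, $Q(v+w)>\eta$ for some $w\in\langle v_j:j\in J_0\rangle$. For this $w$ we have $\|v+w\|<1/(2d)$.
\end{proof}

\section{The main construction}\label{sec:finite}

From now on $K=12^3=1728$. Call $\theta\in[\frac13,\frac12]^N$ \emph{admissible} if $|\theta_j-\theta_l|\le 1/(7N)$ for all $j,l$. The frequencies $\theta_j$ only serve to move the example between different groups. On a first reading one may take them all equal to $\frac12$.

\begin{proposition}\label{main}
For every $d$ there are $N$ and a $d$-recurrent set $S\subseteq\Z^N$ with the following property. For every admissible $\theta$, there is an $S$-proper colouring of $\Z^N$ with $K$ colours in which the colour of $z$ depends only on $(\theta_jz_j\bmod 1)_{j\le N}$.
\end{proposition}

The rest of this section is the proof.

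\subsection{The group and the set}
Let $r=r(d)$ be as in Lemma~\ref{few}, and put
\[
\Delta=2r+1,\qquad M=8r^2(4\Delta+1)^2,\qquad \Omega=\{-1,1\}^M .
\]
Let $\cT$ be the family of all $\tau\subseteq\Omega$ with $|\tau|\le|\Omega|/(2r)$. Fix an integer $n>4r|\cT|$, write $[n]=\{1,\dots,n\}$, and let
\[
\cD=\{D\subseteq[n]:|D|<n/r\}.
\]
Our group is
\[
\Z^N=(\Z^M)^n\times\Z^{\cD},\qquad N=nM+|\cD| .
\]
We write its elements as $(x,a)$, with \emph{blocks} $x_1,\dots,x_n\in\Z^M$ and \emph{counters} $a_D\in\Z$ for $D\in\cD$.

Let $B\subseteq\Z^M$ be the set of vectors with at most $r$ coordinates different from $1$. For $h\in\Z^M$, let $h^{(i)}\in(\Z^M)^n$ have $h$ in block $i$ and $0$ in all other blocks. Define
\[
S=\bigl\{(h^{(i)},u):\ i\in[n],\ h\in B,\ u\in\Z^{\cD},\ u_D=1\text{ whenever }i\in D\bigr\}.
\]
Note that $u_D$ is unrestricted when $i\notin D$.

\subsection{The set $S$ is $d$-recurrent}
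Let $\psi:\Z^N\to\T^d$ be a homomorphism. Apply Lemma~\ref{few} to the images of the standard basis vectors of $\Z^{\cD}$. This gives $\cD_0\subseteq\cD$ with $|\cD_0|\le r$. Each member of $\cD_0$ has fewer than $n/r$ elements, so some $i\in[n]$ lies in no member of $\cD_0$.

Start with the all-ones vector of $\Z^{\cD}$. By the choice of $\cD_0$, we can alter its coordinates in $\cD_0$ to obtain $u$ with $\|\psi(0,u)\|<1/(2d)$. By the choice of $i$, we still have $u_D=1$ whenever $i\in D$.

Now apply Lemma~\ref{few} to the images of the $M$ standard basis vectors of block $i$. We can alter at most $r$ coordinates of the all-ones vector of $\Z^M$ to obtain $h\in B$ with $\|\psi(h^{(i)},0)\|<1/(2d)$. Then $(h^{(i)},u)\in S$ and $\|\psi(h^{(i)},u)\|<1/d$.

\subsection{Colourings of a single block}
Fix an admissible $\theta$. Denote its coordinates by $\theta_{ij}$ (for $i\in[n]$, $j\in[M]$) and $\theta_D$ (for $D\in\cD$). For $i\in[n]$, $t\in\Omega$ and $y\in\Z^M$, put
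\[
W_{i,t}(y)=\sum_{j=1}^Mt_j\,e(\theta_{ij}y_j),\qquad
\tau_i(y)=\{t\in\Omega:|W_{i,t}(y)|\le2\Delta\}.
\]
Define $\qd:\C\to\Z/4\Z$ by $\qd(0)=0$, and by $\qd(z)=l$ if $z\neq0$ and $\arg z\in[l\pi/2,(l+1)\pi/2)$. Each $t$ gives a colouring $\qd\circ W_{i,t}$ of block $i$. We think of $\tau_i(y)$ as the set of those $t$ for which $y$ is bad.

\begin{lemma}\label{edge}
Let $y\in\Z^M$ and $h\in B$. If $\qd W_{i,t}(y)=\qd W_{i,t}(y+h)$, then $t\in\tau_i(y)$ and $t\in\tau_i(y+h)$.
\end{lemma}

\begin{proof}
Put $z=W_{i,t}(y)$, $z'=W_{i,t}(y+h)$ and $\omega=e(\theta_{11})$. An index $j$ with $h_j=1$ contributes at most $|e(\theta_{ij})-\omega|\le2\pi/(7N)$ to $|z'-\omega z|$. Each of the at most $r$ other indices contributes at most $2$. Hence $|z'-\omega z|\le\Delta$. If $z$ or $z'$ is zero, we are done.

Otherwise, the angle between $z$ and $z'$ is less than $\pi/2$, while the angle between $z$ and $\omega z$ is at least $2\pi/3$. So the angle between $z'$ and $\omega z$ is at least $\pi/6$. This implies $|z'-\omega z|\ge\frac12\max(|z|,|z'|)$, and therefore $|z|,|z'|\le2\Delta$.
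\end{proof}

\begin{lemma}\label{rare}
For all $i$ and $y$ we have $\tau_i(y)\in\cT$.
\end{lemma}

\begin{proof}
This is Erd\H os's Littlewood--Offord argument \cite{Er}. Each of the numbers $e(\theta_{ij}y_j)$ has real or imaginary part of absolute value at least $\frac12$. Suppose this holds for the real part for $m\ge M/2$ indices $j$; the other case is identical.

Choose $t\in\Omega$ uniformly at random, and condition on the signs $t_j$ at the remaining indices. Identify a choice of the $m$ free signs with the set of those free $j$ for which $\operatorname{Re}(t_je(\theta_{ij}y_j))>0$. Enlarging this set increases $\operatorname{Re}W_{i,t}(y)$ by at least $1$. So the choices that place $\operatorname{Re}W_{i,t}(y)$ in a given half-open interval of length $1$ form an antichain. By Sperner's theorem, they have probability at most $2^{-m}\binom m{\lfloor m/2\rfloor}\le m^{-1/2}$. The interval $[-2\Delta,2\Delta]$ is covered by $4\Delta+1$ such intervals. Hence
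\[
\frac{|\tau_i(y)|}{|\Omega|}\le(4\Delta+1)\sqrt{2/M}=\frac1{2r}.\qedhere
\]
\end{proof}

\subsection{Three ways to choose $t$}
For $x\in(\Z^M)^n$ and $t\in\Omega$, the set of bad blocks is
\[
D_t(x)=\{i\in[n]:t\in\tau_i(x_i)\}.
\]
The \emph{histogram} of $x$ is the vector $\nu(x)\in\Z^{\cT}$ given by
\[
\nu_\tau(x)=|\{i\in[n]:\tau_i(x_i)=\tau\}| .
\]

\begin{lemma}\label{three}
There are maps $\sigma_0,\sigma_1,\sigma_2:(\Z^M)^n\to\Omega$, depending only on the histogram, such that:
\begin{enumerate}
\item[(a)] $D_{\sigma_b(x)}(x)\in\cD$ for all $x$ and all $b\in\{0,1,2\}$;
\item[(b)] if $x$ and $x'$ differ in at most one block, then $\sigma_b(x)=\sigma_b(x')$ for some $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $b\in\{0,1,2\}$ consider the rounded histogram
\[
C_b(x)=\Bigl(\Bigl\lfloor\frac{\nu_\tau(x)+b}{3}\Bigr\rfloor\Bigr)_{\tau\in\cT}.
\]
In each nonempty fibre of $C_b$ choose a point $x^*$. By Lemma~\ref{rare},
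\[
\frac1{|\Omega|}\sum_{t\in\Omega}|D_t(x^*)|=\sum_{i=1}^n\frac{|\tau_i(x_i^*)|}{|\Omega|}\le\frac n{2r}.
\]
Choose $t$ with $|D_t(x^*)|\le n/(2r)$, and let $\sigma_b$ equal $t$ on the whole fibre.

If $x$ lies in this fibre, then $|\nu_\tau(x)-\nu_\tau(x^*)|\le2$ for every $\tau$. Since $n>4r|\cT|$, we get
\[
|D_t(x)|=\sum_{\tau\ni t}\nu_\tau(x)\le\frac n{2r}+2|\cT|<\frac nr .
\]
This proves (a).

Suppose $x$ and $x'$ differ in at most one block. Then $\nu(x)$ and $\nu(x')$ differ in at most two entries, each by $1$. For any integer $m$, there is exactly one $b\in\{0,1,2\}$ with $\lfloor(m+b)/3\rfloor\ne\lfloor(m+1+b)/3\rfloor$. So each changed entry rules out one value of $b$, and $C_b(x)=C_b(x')$ for at least one $b$. This proves (b).
\end{proof}

\subsection{The colouring}
Define $\arc:\T\to\{0,1,2\}$ by $\arc(z)=l$ for $z\in[l/3,(l+1)/3)$. Adding an element of $[\frac13,\frac12]$ to $z$ always changes $\arc(z)$. For $b\in\{0,1,2\}$ put
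\[
c_b(x,a)=\Bigl(\ \sum_{i=1}^n\qd W_{i,t}(x_i),\ \ \arc(\theta_Da_D)\Bigr),
\quad\text{where } t=\sigma_b(x),\ D=D_t(x).
\]
The sum is taken in $\Z/4\Z$, and the counter $a_D$ exists by Lemma~\ref{three}(a). Let $c=(c_0,c_1,c_2)$. This colouring has at most $12^3=K$ colours. It depends only on the numbers $\theta_{ij}(x_i)_j$ and $\theta_Da_D$ modulo $1$.

It remains to check that $c$ is $S$-proper. Let $(x',a')=(x,a)+(h^{(i)},u)$ with $i,h,u$ as in the definition of $S$. By Lemma~\ref{three}(b), there is $b$ with $\sigma_b(x)=\sigma_b(x')=:t$.

\emph{Case 1: $\qd W_{i,t}(x_i)\ne\qd W_{i,t}(x_i+h)$.} All other blocks are unchanged. So the first components of $c_b(x,a)$ and $c_b(x',a')$ differ.

\emph{Case 2: $\qd W_{i,t}(x_i)=\qd W_{i,t}(x_i+h)$.} By Lemma~\ref{edge}, $i$ belongs to both $D_t(x)$ and $D_t(x')$. All other blocks are unchanged, so $D_t(x)=D_t(x')=:D$. Since $i\in D$, we have $a'_D=a_D+1$. So the second components of $c_b(x,a)$ and $c_b(x',a')$ differ.

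In both cases $c(x,a)\ne c(x',a')$. This proves Proposition~\ref{main}.\qed

\section{Proof of Theorem \ref{A}: bounded exponent}\label{sec:bounded}

Let $G$ be infinite of exponent $p_1\cdots p_m$, where the $p_l$ are primes, not necessarily distinct. Each group $p_1\cdots p_{l-1}G/p_1\cdots p_lG$ is a quotient of $G/p_lG$. Hence $G/pG$ is an infinite vector space over $\F_p$ for some prime $p$.

For each $d$, take $S_d\subseteq\Z^{N_d}$ from Proposition~\ref{main}. Use the admissible vector with all entries equal to $\lfloor p/2\rfloor/p$. The resulting colouring factors through a map $c^{d}:\F_p^{N_d}\to\Z/K\Z$. We label the colours so that $c^{d}(0)=0$.

Choose a surjective homomorphism $\rho=(\rho_d)_d:G\to\bigoplus_{d\ge1}\F_p^{N_d}$. By lifting basis vectors, choose homomorphisms $\lambda_d:\Z^{N_d}\to G$ such that $\rho_d\lambda_d$ is reduction modulo $p$ and $\rho_{d'}\lambda_d=0$ for $d'\ne d$. Put
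\[
S=\bigcup_d\lambda_d(S_d),\qquad c(g)=\sum_dc^{d}(\rho_d(g))\in\Z/K\Z .
\]
The set $S$ is $d$-recurrent for every $d$, so it is Bohr recurrent. The sum defining $c(g)$ has finitely many nonzero terms. Adding an element of $\lambda_d(S_d)$ to $g$ changes the $d$-th term and no other. So $c$ is $S$-proper.\qed

\medskip
When $p=2$, all the $W_{i,t}$ are real and $\theta_Da_D\in\{0,\frac12\}$ modulo $1$. Each of the six components of the colouring in Proposition~\ref{main} then takes at most two values, so $K$ can be replaced by $64$.

\section{Proof of Theorem \ref{A}: unbounded exponent}

Put $\gamma=1/(4K)=1/6912$. We first transfer the construction to the circle.

\begin{lemma}\label{circle}
For every $d$ there are a finite $d$-recurrent set $E\subseteq\Z$ of positive integers, an integer $P>\max E$, and a trigonometric polynomial $F:\T\to\R^2$ such that
\[
\|F(x+h/P)-F(x)\|\ge2\gamma\qquad\text{for all }x\in\T,\ h\in E.
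\]
\end{lemma}

\begin{proof}
Take $S\subseteq\Z^N$ from Proposition~\ref{main}. Choose distinct primes $p_1,\dots,p_N\ge7N$. The vector with entries $\theta_j=(p_j-1)/(2p_j)$ is admissible. So there is an $S$-proper colouring $c:\Z^N\to\{0,\dots,K-1\}$ such that $c(z)$ depends only on $(z_j\bmod p_j)_j$.

By the Chinese remainder theorem, there is a homomorphism $\pi:\Z^N\to\Z$ with $\pi(z)\equiv z_j\pmod{p_j}$ for all $z$ and $j$. Put $c'(m)=c(m,\dots,m)$ for $m\in\Z$. For $s\in S$ we have
\[
c'(m+\pi(s))=c\bigl((m,\dots,m)+s\bigr)\ne c'(m).
\]
Thus $c'$ is $\pi(S)$-proper, and in particular $0\notin\pi(S)$. Take a finite $d$-recurrent subset of $\pi(S)$, and let $E$ be the set of absolute values of its elements. Then $E$ is $d$-recurrent and $c'$ is $E$-proper. Let $P>\max E$ be a multiple of $p_1\cdots p_N$, so that $c'$ has period $P$.

Choose a continuous map $\widetilde F=(\widetilde F_1,\widetilde F_2):\T\to\R^2$ such that, for $m\in\Z$,
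\[
\widetilde F_1(x)=\frac{c'(m)}K\ \text{ if }|Px-m|\le\tfrac14,\qquad
\widetilde F_2(x)=\frac{c'(m)}K\ \text{ if }|Px-m-\tfrac12|\le\tfrac14 .
\]
Every $x$ satisfies one of the two conditions for some $m$. Then $x+h/P$ satisfies the same condition with $m+h$ in place of $m$. Hence $\|\widetilde F(x+h/P)-\widetilde F(x)\|\ge1/K=4\gamma$ for $h\in E$. Let $F$ be a trigonometric polynomial that is uniformly within $\gamma$ of $\widetilde F$ in each coordinate.
\end{proof}

For each $j\ge1$, fix $E_j,P_j,F_j$ as in Lemma~\ref{circle} with $d=j$. Fix also $L_j\ge1$ with $|F_j(x)-F_j(y)|_\infty\le L_j\|x-y\|$ for all $x,y\in\T$. The next lemma lets us add the maps $F_j$ with little interference between them.

\begin{lemma}\label{glue}
Let $G$ be an abelian group. Suppose that elements $g_i\in G$ and homomorphisms $\varphi_j:G\to\T$ satisfy
\begin{equation}\label{biorth}
\Bigl\|\varphi_j(g_i)-\frac{\delta_{ij}}{P_i}\Bigr\|\le\varepsilon_{ij}:=\frac{\gamma}{2^jL_jP_i}\qquad(i,j\ge1),
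\end{equation}
where $\delta_{ij}$ is the Kronecker delta. Then $S=\{hg_i:i\ge1,\ h\in E_i\}$ is Bohr recurrent. Moreover, for all $z_1,z_2,\ldots\in\T$, the series
\[
\sum_{j\ge1}\bigl(F_j(z_j+\varphi_j(g))-F_j(z_j)\bigr)
\]
converges absolutely for every $g\in\langle g_1,g_2,\dots\rangle$, and for $g\in S$ its sum $v$ satisfies $\|v\|\ge\gamma$.
\end{lemma}

\begin{proof}
The set $\{hg_i:h\in E_i\}$ is a homomorphic image of $E_i$, so it is $i$-recurrent. Hence $S$ is Bohr recurrent. Absolute convergence follows from $\sum_jL_j\|\varphi_j(g_i)\|<\infty$.

Let $g=hg_i$ with $h\in E_i$. Since $0<h<P_i$, \eqref{biorth} gives $\|\varphi_j(g)-\delta_{ij}h/P_i\|\le\gamma2^{-j}/L_j$ for every $j$. So $v$ differs from $F_i(z_i+h/P_i)-F_i(z_i)$ by at most $\sum_j\gamma2^{-j}=\gamma$ in each coordinate. By Lemma~\ref{circle}, $\|v\|\ge\gamma$.
\end{proof}

Now let $G$ have unbounded exponent, and let $\widehat G=\operatorname{Hom}(G,\T)$ be its compact dual group. For each $m\ge1$ the group $mG$ is infinite. So its annihilator $\{\varphi:m\varphi=0\}$ is a closed subgroup of infinite index in $\widehat G$, and has Haar measure zero.

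We choose $\varphi_1,g_1,\varphi_2,g_2,\dots$ in turn, keeping the $\varphi_j$ linearly independent over $\Z$. At step $j$, the set
\[
\{\varphi\in\widehat G:\|\varphi(g_i)\|<\varepsilon_{ij}\text{ for all }i<j\}
\]
is open and nonempty, so it has positive measure. The set of $\varphi$ with $m\varphi\in\langle\varphi_1,\dots,\varphi_{j-1}\rangle$ for some $m\ge1$ is a countable union of cosets of null subgroups. Choose $\varphi_j$ in the first set and outside the second. By independence, $(\varphi_1,\dots,\varphi_j):G\to\T^j$ has dense image. So we can choose $g_j$ with $\|\varphi_l(g_j)-\delta_{jl}/P_j\|\le\varepsilon_{jl}$ for all $l\le j$. The resulting sequences satisfy \eqref{biorth}.

Let $S$ be as in Lemma~\ref{glue}. Choose a representative of each coset of $\langle g_1,g_2,\dots\rangle$, and let $\bar x$ be the representative of the coset of $x$. Define
\[
\Phi:G\to\T^2,\qquad \Phi(x)=\sum_{j\ge1}\bigl(F_j(\varphi_j(x))-F_j(\varphi_j(\bar x))\bigr)\bmod\Z^2 .
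\]
By Lemma~\ref{glue}, the series converges, and $\|\Phi(x+s)-\Phi(x)\|\ge\gamma$ for all $x\in G$ and $s\in S$. Partition $\T^2$ into $(4K)^2$ half-open squares of side $\gamma$, and colour $x$ by the square containing $\Phi(x)$. This colouring is $S$-proper. Together with Section~\ref{sec:bounded}, this proves Theorem~\ref{A}.\qed

\section{Proof of Theorem \ref{B}}

We take $G=\Z$ and arrange that all the $\varphi_j$ are multiples of one character. The cocycle is then a lacunary sum of coboundaries, as in Furstenberg's examples \cite{Fu}.

\subsection*{The rotation}
Put $q_1=1$. Given $q_j$, choose a positive multiple $g_j$ of $q_j$ so large that
\begin{enumerate}
\item[(i)] $2q_j/g_j\le\gamma/(2^jL_j)$;
\item[(ii)] $|F_j(q_jz+\eta)-F_j(q_jz)|_\infty\le2^{-j}$ whenever $z\in\C$, $|\operatorname{Im}z|\le j$ and $0\le\eta\le2/g_j$.
\end{enumerate}
In (ii) we regard $F_j$ as an entire $1$-periodic function, so it is uniformly continuous on horizontal strips. Put $q_{j+1}=q_jP_jg_j$. Finally, let
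\[
\alpha=\sum_{l\ge2}\frac1{q_l},\qquad\varphi_j(m)=mq_j\alpha\bmod1 .
\]
Since $q_{l+1}\ge2q_l$, each tail of this series is at most twice its first term. The fractional part of $q_j\alpha$ therefore lies in $(0,2/g_j]$. These fractional parts are nonzero and tend to $0$, so $\alpha$ is irrational.

We check \eqref{biorth}. In the series $g_iq_j\alpha=\sum_lg_iq_j/q_l$, the terms with $l\le\max(i,j)$ are integers. The other terms are estimated as follows.
\begin{itemize}
\item If $j<i$, they sum to at most $2q_j/(q_iP_i)\le2/(g_jP_i)$, because $q_i\ge q_jg_j$.
\item If $j=i$, the first of them equals $1/P_i$. The rest sum to at most $2/(P_ig_{i+1})\le2/(g_jP_i)$.
\item If $j>i$, they sum to at most $2g_i/g_j\le2q_j/(g_jP_i)$, because $g_iP_i\le q_j$.
\end{itemize}
In each case $\|\varphi_j(g_i)-\delta_{ij}/P_i\|\le2q_j/(g_jP_i)$, which is at most $\varepsilon_{ij}$ by (i). Let $S_0\subseteq\N$ be the Bohr recurrent set given by Lemma~\ref{glue}.

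\subsection*{The cocycle}
Define
\[
f_0(x)=\sum_{j\ge1}\bigl(F_j(q_jx+q_j\alpha)-F_j(q_jx)\bigr).
\]
By (ii), the series converges uniformly on horizontal strips in $\C$. So $f_0:\T\to\R^2$ is real-analytic. For $m\in\N$, telescoping gives
\[
\sum_{l=0}^{m-1}f_0(x+l\alpha)=\sum_{j\ge1}\bigl(F_j(q_jx+\varphi_j(m))-F_j(q_jx)\bigr).
\]
By Lemma~\ref{glue}, this vector is at distance at least $\gamma$ from $\Z^2$ for all $x\in\T$ and $m\in S_0$.

For $\beta\in\R^2$, put $f=f_0+\beta$ and $S=\{m\in S_0:\|m\beta\|<\gamma/2\}$. The intersection of two Bohr neighbourhoods of $0$ is again one, so $S$ is Bohr recurrent. The map $T(x,y)=(x+\alpha,y+f(x))$ satisfies
\[
\|T^mz-z\|\ge\gamma/2\qquad\text{for all }m\in S,\ z\in\T^3 .
\]

\subsection*{Minimality}
It remains to choose $\beta$. We use Furstenberg's classical criterion (\cite{Fu}; see also \cite[Chapter 3]{FuBook}). It says that $T$ is uniquely ergodic unless, for some $\xi\in\Z^2\setminus\{0\}$, the equation
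\[
w(x+\alpha)=e(\xi\cdot f(x))\,w(x)\quad\text{for a.e. }x
\]
has a measurable solution $w:\T\to\C$ with $|w|=1$.

Fix $\xi\ne0$, and suppose that solutions exist for both $\beta$ and $\beta'$. Their quotient is an eigenfunction of the rotation by $\alpha$, so $\xi\cdot(\beta-\beta')\in\Z\alpha+\Z$. Hence the set of $\beta$ admitting a solution lies in a countable union of lines. Taking the union over $\xi$, we see that $T$ is uniquely ergodic for almost every $\beta$. Its invariant measure is Lebesgue measure, which has full support, so $T$ is then also minimal.\qed

\section{Proof of Corollary \ref{C}}

Let $H\le G$ be an infinite abelian subgroup, and take $S\subseteq H$ from Theorem~\ref{A}. The closure of the image of $H$ in any compact group is a compact abelian group, whose topology is generated by its characters. So every Bohr neighbourhood of the identity in $G$ intersects $H$ in a Bohr neighbourhood of the identity of $H$, and therefore meets $S$. It suffices to find a syndetic $A\subseteq G$ with $AA^{-1}\cap S=\varnothing$.

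Let $X$ be the set of all $c:G\to\{1,\dots,k\}$ with $c(sx)\ne c(x)$ for all $s\in S$ and $x\in G$. Colouring each coset $Hx$ separately by Theorem~\ref{A} shows that $X$ is nonempty. It is compact in the product topology, and $G$ acts on it by $(g\cdot c)(x)=c(xg)$.

Choose a minimal nonempty closed invariant set $X_0\subseteq X$ and a point $c\in X_0$. The set $U=\{c'\in X_0:c'(1)=c(1)\}$ is nonempty and open in $X_0$. By minimality and compactness, $X_0=F\cdot U$ for some finite $F\subseteq G$. Put
\[
A=\{g\in G:g\cdot c\in U\}=\{g\in G:c(g)=c(1)\}.
\]
Then $G=FA$. Since $A$ is a colour class of $c$, we have $AA^{-1}\cap S=\varnothing$.

Finally, every infinite elementary amenable group has an infinite abelian subgroup. This is clear if it has an element of infinite order. Otherwise it is locally finite \cite{Chou}, and every infinite locally finite group has an infinite abelian subgroup \cite{HK}.\qed

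\section{Remarks}

\subsection*{Finite cyclic groups}
The finitary form of the question also has a negative answer. Fix $d$, and take $E,P,F$ from Lemma~\ref{circle}. The set $S=\lfloor m/P\rfloor E$ is $d$-recurrent in $\Z/m\Z$. Colour $x\in\Z/m\Z$ by the square of side $\gamma$ that contains $F(x/m)$. By uniform continuity of $F$, this colouring is $S$-proper for all large $m$. Thus every sufficiently large cyclic group has a partition into $6912^2$ classes $A_i$ such that $\bigcup_i(A_i-A_i)$ contains no Bohr neighbourhood of $0$ of rank $d$ and radius $1/d$.

\subsection*{What is not settled here}
We do not know the least possible $k$ in Theorem~\ref{A}. We do not know whether $A-A$ must contain a \emph{translate} of a Bohr neighbourhood when $A$ is syndetic. Glasner \cite{Gl} showed that a minimally almost periodic monothetic Polish group acting on a compact space without fixed points would give a negative answer to Katznelson's question. Our construction does not produce such a group.

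\end{document}
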